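\documentclass[12pt,reqno]{amsart}
\usepackage[textheight=22cm,textwidth=16.6cm,centering]{geometry}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\loc}{{\rm loc}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Regularity of stable weak solutions without convexity]{Stable weak solutions with monotone nonlinearities\\ are smooth up to dimension 9}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for $n\le 9$ and for every nonnegative and nondecreasing nonlinearity $f$, \emph{all stable $W^{1,2}$ weak solutions of $-\Delta u=f(u)$ are classical in the interior of the domain.}

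The theorem of Cabr\'e, Figalli, Ros-Oton, and Serra is an a priori estimate for solutions already known to be smooth. It applies to weak solutions through an approximation procedure that needs $f$ to be convex. We remove convexity in the whole optimal range of dimensions.

The proof works directly on the weak solution. It tests stability with a function built from the Newtonian potentials of the superlevel sets of $f(u)$, and rests on a new inequality for pairs of nested sets.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ be open and let $f:\R\to\R$. Solutions of
\begin{equation}\label{eq}
-\Delta u=f(u)\qquad\text{in }\Omega
\end{equation}
are the critical points of $\int(\frac12|\nabla u|^2-F(u))\,dx$, where $F'=f$. Those with nonnegative second variation are called stable. The natural space for this functional is $W^{1,2}$, and the basic regularity question is whether a stable solution in this space must be smooth.

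The function $-2\log|x|$ shows that the answer is negative for $n\ge10$. For $n\le9$, the model nonlinearities were treated by Crandall and Rabinowitz \cite{CR}, and Brezis \cite{Br} asked about general convex ones. His problem was solved by Cabr\'e, Figalli, Ros-Oton, and Serra \cite{CFRS}. Their Theorem 1.2 states that, if $n\le9$ and $f\ge0$ is locally Lipschitz, then every stable solution $u\in C^2(B_1)$ satisfies
\begin{equation}\label{apriori}
\|u\|_{C^\alpha(\overline B_{1/2})}\le C\|u\|_{L^1(B_1)}
\end{equation}
with dimensional constants $\alpha>0$ and $C$. Huang, Zhou, and Zou \cite{HZZ} have recently obtained an a priori H\"older estimate for sign-changing $f$.

These estimates take the smoothness of $u$ as a hypothesis. To conclude that a $W^{1,2}$ stable solution is smooth, the results for general nonlinearities assume either symmetry of $u$ or convexity of $f$. Interior regularity of weak solutions has been proved:
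\begin{itemize}
\item by Cabr\'e and Capella \cite{CC}, for $n\le9$ and $u$ radial;
\item in \cite{CFRS}, for $n\le9$ and $f$ nonnegative, nondecreasing, and convex;
\item by Dupaigne and Farina \cite{DF}, for $n\le9$, $u\ge0$, and $f$ nonnegative and convex;
\item by Peng, Zhang, and Zhou \cite{PZZ}, for $n\le5$ and $f$ nondecreasing and convex;
\item in \cite{HZZ}, for $n\le9$ and $f$ convex.
\end{itemize}
See also \cite{Kum} for extremal solutions under a relaxed convexity condition, and \cite{Dup,C26} for an account of the subject.

Convexity is used to approximate $u$ from below by smooth stable solutions. The limit of the approximating sequence is identified with $u$ by a uniqueness theorem, which is false for nonconvex $f$, even increasing \cite[Remark 4]{DF}. Dupaigne and Farina point out, after their approximation result \cite[Theorem 5]{DF}, that they do not know whether convexity can be dropped. To our knowledge, the following was open already for $n=3$.

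\medskip
\noindent\textbf{Question:} \emph{Let $n\le9$ and let $f$ be nonnegative and nondecreasing. Is every stable $W^{1,2}$ weak solution of \eqref{eq} locally bounded?}
\medskip

In this paper we show that it is.

\subsection{Main results}
We use the notion of solution of \cite{CFRS}. For a locally Lipschitz $f$, let $f'_-(t):=\liminf_{h\to0}(f(t+h)-f(t))/h$.

\begin{definition}
A function $u\in W^{1,2}_\loc(\Omega)$ is a \emph{weak solution} if $f(u)\in L^1_\loc(\Omega)$ and \eqref{eq} holds in the sense of distributions. It is \emph{stable} if, in addition, $f'_-(u)\in L^1_\loc(\Omega)$ and
\begin{equation}\label{stab}
\int_\Omega\bigl(|\nabla\xi|^2-f'_-(u)\xi^2\bigr)\,dx\ge0\qquad\text{for all }\xi\in C_c^\infty(\Omega).
\end{equation}
\end{definition}

\begin{theorem}\label{main}
Let $n\le9$, let $\Omega\subset\R^n$ be open, and let $f:\R\to\R$ be locally Lipschitz, nonnegative, and nondecreasing. Let $u\in W^{1,2}_\loc(\Omega)$ be a stable weak solution of \eqref{eq}.

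Then $u\in C^2(\Omega)$. In particular, $u$ is smooth if $f$ is smooth, and \eqref{apriori} holds when $\Omega=B_1$.
\end{theorem}

There is no growth condition on $f$, and $u$ is not assumed to be stationary for inner variations. The dimension is optimal. The energy assumption is also needed: for $n\ge3$ and $p$ slightly larger than $\frac n{n-2}$, a multiple of $|x|^{-2/(p-1)}$ is a stable distributional solution of $-\Delta u=u^p$ that is not in $W^{1,2}_\loc$; see \cite{BV}. Theorem \ref{main} is an interior result, and we do not address regularity up to the boundary.

The theorem extends to solutions of finite Morse index. These are the ones for which the subspaces of $C^\infty_c(\Omega)$ where the form in \eqref{stab} is negative definite have bounded dimension.

\begin{corollary}\label{morse}
Let $n$, $\Omega$, and $f$ be as in Theorem \ref{main}. Every weak solution with $f'_-(u)\in L^1_\loc(\Omega)$ and finite Morse index belongs to $C^2(\Omega)$.
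\end{corollary}

\subsection{Idea of the proofs}
The test functions $x\cdot\nabla u$ of \cite{CFRS} and $|\nabla u|$ of Sternberg and Zumbrun \cite{SZ} are admissible once $u\in W^{2,2}_\loc$. Our task is to gain this derivative. We cannot cut off around the singular set, since a priori $u$ could be unbounded in every ball.

Let $g=f(u)$, and let $\|\cdot\|_*$ be the norm of $\dot H^{-1}$. Since $f'\ge0$, stability has a dual form, which up to localization reads
\begin{equation}\label{dualintro}
\bigl\|\phi|\nabla g|\bigr\|_*^2\le\int\phi^2\,\nabla g\cdot\nabla u\,dx\qquad\text{for all }\phi\ge0.
\end{equation}
No derivative of $\phi$ appears here. We use \eqref{dualintro} twice, in dimension $n=9$.

The main choice is
\[
\phi(x)=g(x)^{2/11}\sqrt{v_{g(x)}(x)},\qquad v_y:=\text{the Newtonian potential of the set }\{g>y\}.
\]
If $g$ is radially decreasing, the square root is a multiple of $|x|$. In general it measures the local size of the level set through $x$. It thus plays the role of the dilation field, acting at once on all the pieces of the level set, however many they are. We show that for this choice the right-hand side of \eqref{dualintro} is at most $1-\delta$ times the left-hand side, up to errors controlled by the finite energy of $u$. By the coarea formula, this is a statement about pairs of nested sets (Lemma \ref{pair}). It gives $g^{13/11}\in H^{-1}_\loc$.

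The second choice is a function of $g$ alone. Together with a sharp inequality for $\||\nabla w|\|_*$ (Lemma \ref{kato}), it upgrades the previous bound to $g\in L^2_\loc$. From there we can follow \cite{CFRS} and \cite{C22}.

\subsection{Structure of the paper}
Section \ref{s:pot} contains the inequalities for Newtonian potentials, which do not involve the equation. The $H^{-1}$ estimate is proved in Section \ref{s:energy}, and the $W^{2,2}$ estimate in Section \ref{s:W22}. Section \ref{s:proof} gives the proofs of Theorem \ref{main} and Corollary \ref{morse}.

\section{Inequalities for Newtonian potentials}\label{s:pot}

Let $n\ge3$, and set
\[
c:=\frac n{n-2},\qquad G(x):=\frac{|x|^{2-n}}{(n-2)|S^{n-1}|},\qquad G\rho:=G*\rho .
\]
For $\rho\ge0$ integrable and compactly supported, we write
\[
\|\rho\|_*:=\Bigl(\int\rho\,G\rho\Bigr)^{1/2}=\|\nabla G\rho\|_{L^2}
=\sup\Bigl\{\int\rho\,|\xi|\ :\ \xi\in C_c^\infty(\R^n),\ \|\nabla\xi\|_{L^2}\le1\Bigr\}.
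\]
We have $\int\rho_1G\rho_2\le\|\rho_1\|_*\|\rho_2\|_*$. By the symmetry of $G$, the inequality $G\rho_1\le G\rho_2$ implies $\|\rho_1\|_*\le\|\rho_2\|_*$. Integrals over hypersurfaces are taken with respect to surface measure, and $\nu$ denotes the outer unit normal.

\begin{lemma}\label{kato}
If $w\in W^{1,2}(\R^n)$ has compact support, then $c\,\|w\|_{L^2}^2\le\bigl\||\nabla w|\bigr\|_*^2$.
\end{lemma}

\begin{proof}
By density we may assume that $w$ is smooth. The matrix $R(x):={\rm Id}-2\,x\otimes x/|x|^2$ is orthogonal, and $\dv(GR)=\nabla G-2Gx/|x|^2=c\,\nabla G$. Hence $c\,\nabla Gw=(GR)*\nabla w$, and so $c\,|\nabla Gw|\le G|\nabla w|$. We conclude using $\int w^2=\int\nabla w\cdot\nabla Gw$.
\end{proof}

To a bounded open set $E$ with smooth boundary we associate
\[
v:=G1_E,\qquad Y:=-\nabla v,\qquad \Xi(x):=\int_{\partial E}G(x-\cdot)\,Y\cdot\nu .
\]
Since $\dv Y=1_E$, we have
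\begin{equation}\label{Xi}
\Xi(x)=v(x)-\int_E\nabla v(z)\cdot\nabla G(z-x)\,dz,\qquad
\int\rho\,\Xi=\int_{E^c}\nabla v\cdot\nabla G\rho
\end{equation}
for every $x\in\R^n$ and every bounded $\rho$ with compact support. Let $d\omega$ be the uniform probability measure on $S^{n-1}$. In polar coordinates around $x$, with $\chi_\omega(r):=1_E(x+r\omega)$,
\begin{equation}\label{polar}
v(x)=\frac1{n-2}\int d\omega\int_0^\infty\chi_\omega(r)\,r\,dr,\qquad
\nabla v(x)=\int\omega\,d\omega\int_0^\infty\chi_\omega(r)\,dr .
\end{equation}

The bound $c|Y|^2\le v$ in the next lemma is known; see Tkachev \cite{Tk}. We need it in a more precise form, together with a lower bound for $\Xi$.

\begin{lemma}\label{ray}
At every $x\in\R^n$,
\begin{align}
|Y|^2&\le\frac1n\int d\omega\iint_{0<s<r}\chi_\omega(r)\chi_\omega(s)\,ds\,dr\le\frac vc,\label{grad}\\
\Xi&\ge\frac12|Y|^2+\frac2n\,v+\int d\omega\iint_{0<s<r}\chi_\omega(r)\bigl(1-\chi_\omega(s)\bigr)\Bigl(\frac sr\Bigr)^{n-1}ds\,dr.\label{lower}
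\end{align}
\end{lemma}

\begin{proof}
For a unit vector $e$ we have $\int(\omega\cdot e)_+^2\,d\omega=\frac1{2n}$. Thus \eqref{polar} and the Cauchy--Schwarz inequality give $|Y|^2\le\frac1{2n}\int(\int\chi_\omega\,dr)^2d\omega$. This is the first inequality in \eqref{grad}. The second follows from $\chi_\omega(s)\le1$.

To prove \eqref{lower} we take $x=0$. By \eqref{Xi},
\[
v(0)-\Xi(0)=-\int d\omega\int_0^\infty\chi_\omega(r)\,\partial_rv(r\omega)\,dr .
\]
Let $\{\Theta_j\}$ be a real orthonormal basis of $L^2(d\omega)$ made of spherical harmonics. Write $\chi_\omega(r)=\sum a_j(r)\Theta_j(\omega)$ and $v(r\omega)=\sum b_j(r)\Theta_j(\omega)$. If $\Theta_j$ has degree $\ell$, the expansion of the Newtonian kernel gives
\[
(2\ell+n-2)\,b_j(r)=r^{2-n-\ell}\int_0^ra_j(s)s^{n-1+\ell}\,ds+r^\ell\int_r^\infty a_j(s)s^{1-\ell}\,ds .
\]
Set $Q_m(a):=\iint_{0<s<r}a(r)a(s)(s/r)^m\,ds\,dr$. Differentiating $b_j$, we find
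\[
v(0)-\Xi(0)=\sum_jq_j,\qquad q_j:=\frac{(n-2+\ell)\,Q_{n-1+\ell}(a_j)-\ell\,Q_{\ell-1}(a_j)}{2\ell+n-2},
\]
where the second term is absent if $\ell=0$.

With $A(\tau):=e^\tau a(e^\tau)$, Plancherel's theorem gives, for $m>0$,
\[
Q_m(a)=\frac12\iint A(\tau)A(\tau')e^{-m|\tau-\tau'|}\,d\tau\,d\tau'=\frac1{2\pi}\int_\R\frac m{m^2+k^2}\,|\widehat A(k)|^2\,dk .
\]
Hence $Q_m/m$ is nonincreasing in $m$. Moreover,
\[
(n-2+\ell)(n-1+\ell)-\ell(\ell-1)=(n-1)(2\ell+n-2).
\]
For $\ell\ge2$, these two facts yield $q_j\le\frac{n-1}{n-1+\ell}Q_{n-1+\ell}(a_j)\le Q_{n-1}(a_j)$. For $\ell=0$ we have $q_j=Q_{n-1}(a_j)$. For $\ell=1$ we may take $\Theta_j=\sqrt n\,\omega_j$, $1\le j\le n$, and by \eqref{polar}
\[
q_j=\frac{n-1}nQ_n(a_j)-\frac1{2n}\Bigl(\int_0^\infty a_j\,dr\Bigr)^2\le Q_{n-1}(a_j)-\frac12\bigl(\partial_jv(0)\bigr)^2 .
\]
Summing over $j$, we get $v(0)-\Xi(0)\le\int Q_{n-1}(\chi_\omega)\,d\omega-\frac12|Y(0)|^2$. Since $\int_0^r(s/r)^{n-1}ds=r/n$, the integral $\int Q_{n-1}(\chi_\omega)\,d\omega$ equals $\frac{n-2}nv(0)$ minus the last term in \eqref{lower}. The result follows.
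\end{proof}

From now until the end of Section \ref{s:W22} we take $n=9$, so that $c=9/7$. The following is our main geometric inequality.

\begin{lemma}\label{pair}
Let $E_1\subset\subset E$ be nonempty bounded open sets of $\R^9$ with smooth boundary. Let $v_1,Y_1$ and $v,Y$ be the associated functions, and define
\begin{gather*}
I:=\int_{\partial E}v\,Y_1\cdot\nu,\qquad J:=\int_{\partial E_1}v_1\,Y\cdot\nu,\qquad D:=\int_{E_1^c}|Y_1|^2,\\
\Gamma:=\frac1c\int_{x\in\partial E}\int_{z\in\partial E_1}G(x-z)\sqrt{v(x)\,v_1(z)} .
\end{gather*}
Then $I\le\Gamma$ and, for every $\mu>0$,
\begin{equation}\label{kappa}
\mu\,\Gamma-J\ge\kappa(\mu)D,\qquad\text{where}\quad
\kappa(\mu):=\frac{19}{25}\mu-1-\frac{50}{39}\Bigl(\frac{64}{81}\mu-\frac{16}9+\frac1\mu\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $E_2:=E\setminus\overline{E_1}$, with associated functions $v_2=v-v_1$, $Y_2$, and $\Xi_2$. Set
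\[
K:=\int_{E_1}v_2=\int_{E_2}v_1\ge0,\qquad t:=\int_{E_1}Y_1\cdot Y_2 .
\]
The divergence theorem gives $D=\int_{\partial E_1}v_1Y_1\cdot\nu$ and
\begin{equation}\label{ids}
I=\int_{E^c}Y\cdot Y_1,\qquad J=D-t,\qquad\int_{\partial E_1}v_2\,Y_1\cdot\nu=K-t .
\end{equation}

\smallskip\noindent
\textbf{Step 1:} \emph{We show that $I\le\Gamma$.}

Let $Z:=1_{E^c}Y$ and $Z_1:=1_{E_1^c}Y_1$, so that $I=\int Z\cdot Z_1$. Outside $E$, the field $Y$ has no divergence and no curl. Thus $\dv Z$ and ${\rm curl}\,Z=(\partial_iZ^j-\partial_jZ^i)_{i<j}$ are measures on $\partial E$, with densities $Y\cdot\nu$ and $\nu\wedge Y$. The same holds for $Z_1$. By Plancherel's theorem,
\[
I=\int_{x\in\partial E}\int_{z\in\partial E_1}G(x-z)\Bigl[(Y\cdot\nu)(x)\,(Y_1\cdot\nu)(z)+(\nu\wedge Y)(x)\cdot(\nu\wedge Y_1)(z)\Bigr].
\]
Since $(Y\cdot\nu)^2+|\nu\wedge Y|^2=|Y|^2$, the bracket is at most $|Y(x)||Y_1(z)|$. We conclude by \eqref{grad}.

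\smallskip\noindent
\textbf{Step 2:} \emph{We show that, with $\gamma:=\frac{56}{81}\,3^{-1/4}<0.526$,}
\begin{equation}\label{B1}
\Gamma\ge I\ge J+\Bigl(\frac29-\gamma\Bigr)K+\frac{13}{28}\,\frac{t^2}D .
\end{equation}

Writing $Y=Y_1+Y_2$ in \eqref{ids} and using \eqref{Xi} for the set $E_2$, we get
\begin{equation}\label{IJ}
I=\Bigl(D-\int_{E_2}|Y_1|^2\Bigr)+\Bigl(\int_{E_2^c}Y_1\cdot Y_2-t\Bigr)=J+\int_{E_1}\Xi_2-\int_{E_2}|Y_1|^2 .
\end{equation}
We integrate over $E_1$ the inequality \eqref{lower} for the set $E_2$, and use $1-1_{E_2}\ge1_{E_1}$. In the last term we take $x+r\omega$, $-\omega$, and $r-s$ as new variables in place of $x$, $\omega$, and $s$. This gives
\[
\int_{E_1}\Xi_2\ge\frac12\int_{E_1}|Y_2|^2+\frac29K+\int_{E_2}P,
\]
where
\[
P(x):=\int d\omega\iint_{0<s<r}1_{E_1}(x+r\omega)\,1_{E_1}(x+s\omega)\Bigl(1-\frac sr\Bigr)^8ds\,dr .
\]
By the first inequality in \eqref{grad} and by \eqref{polar},
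\[
|Y_1|^2-P\le7\,v_1\int_0^1\Bigl(\frac19-\tau^8\Bigr)_+d\tau=\gamma\,v_1 .
\]
Hence \eqref{IJ} yields $I\ge J+(\frac29-\gamma)K+\frac12\int_{E_1}|Y_2|^2$.

Now let $X:=\int_{E_1}|Y_1|^2$, so that $\int_{E_1}v_1=X+D$. By \eqref{Xi} and \eqref{lower} for the set $E_1$, we have $D\ge\frac12X+\frac29(X+D)$, that is, $X\le\frac{14}{13}D$. Therefore $t^2\le\frac{14}{13}D\int_{E_1}|Y_2|^2$, and \eqref{B1} follows.

\smallskip\noindent
\textbf{Step 3:} \emph{We show that}
\begin{equation}\label{B2}
\Gamma\ge\frac{2\sqrt7}9\,|J|+\frac29(K-t).
\end{equation}

Let $\phi_1:=\sqrt{v_1/c}\ge|Y_1|$. Since $\sqrt{v/c}\ge Y\cdot\nu$ on $\partial E$, inequality \eqref{lower} gives
\[
\Gamma\ge\int_{\partial E_1}\phi_1\,\Xi\ge\int_{\partial E_1}\phi_1\Bigl(\frac12|Y|^2+\frac27\phi_1^2\Bigr)+\frac29\int_{\partial E_1}\phi_1v_2 .
\]
The first integrand is at least $\frac2{\sqrt7}\phi_1^2|Y|=\frac{2\sqrt7}9v_1|Y|$. The last integral is at least $K-t$, by \eqref{ids}.

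\smallskip\noindent
\textbf{Step 4:} \emph{Conclusion.}

We add \eqref{B1} multiplied by $\frac{21}{50}$ and \eqref{B2} multiplied by $\frac{29}{50}$. The coefficient of $K$ is $\frac29-\frac{21}{50}\gamma>0$. Also, $\frac{29}{50}\cdot\frac{2\sqrt7}9>\frac{17}{50}$. Recalling that $J=D-t$, we obtain
\[
\Gamma\ge\frac{19}{25}J-\frac{29}{225}t+\frac{39}{200}\frac{t^2}D=\frac{19}{25}D-\frac89t+\frac{39}{200}\frac{t^2}D .
\]
Thus $\mu\Gamma-J\ge(\frac{19}{25}\mu-1)D-(\frac89\mu-1)t+\frac{39}{200}\mu t^2/D$. Minimizing in $t$ gives \eqref{kappa}.
\end{proof}

We now pass from sets to functions.

\begin{proposition}\label{func}
There is an absolute constant $\delta>0$ with the following property. Let $0<\beta\le\frac2{11}$ and $M>0$, and set $\lambda(y):=\min\{y,M\}^\beta$ and $\Lambda(y):=\int_0^y\lambda$. Let $h\in W^{1,2}(\R^9)$ be nonnegative, bounded, and compactly supported, and define
\[
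v_y:=G1_{\{h>y\}},\qquad\phi(x):=\lambda(h(x))\sqrt{v_{h(x)}(x)/c},\qquad\sigma:=\phi\,|\nabla h| .
\]
Then $\|\Lambda(h)\|_*\le\frac92\|\sigma\|_*$. Moreover, for every compactly supported $\rho\ge0$ with $\|\rho\|_*<\infty$,
\begin{equation}\label{gap}
\int\phi^2\,\nabla h\cdot\nabla G(h+\rho)\le(1-\delta)\|\sigma\|_*^2+M^\beta\|\rho\|_*\|\sigma\|_* .
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1:} \emph{We may assume that $h$ and $\rho$ are smooth.}

Let $h_k$ and $\rho_k$ be mollifications. Then $h_k\to h$ in $W^{1,2}$ and a.e., and $\nabla G(h_k+\rho_k)\to\nabla G(h+\rho)$ in $L^2$. The corresponding functions $\phi_k$ are uniformly bounded. If $h_k(x)\to h(x)$ and $|\{h=h(x)\}|=0$, then $1_{\{h_k>h_k(x)\}}\to1_{\{h>h(x)\}}$ a.e., and so $\phi_k(x)\to\phi(x)$. Only countably many level sets of $h$ have positive measure, and $\nabla h=0$ a.e.\ on them. Hence $\sigma_k\to\sigma$ and $\phi_k^2\nabla h_k\to\phi^2\nabla h$ in $L^2$, with supports in a fixed ball. Both inequalities therefore pass to the limit.

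\smallskip\noindent
\textbf{Step 2:} \emph{The bound on $\Lambda(h)$ and the term with $\rho$.}

By Sard's theorem, $E_y:=\{h>y\}$ has smooth boundary for a.e.\ $y>0$. Let $Y_y$ and $\Xi_y$ be the associated functions. The coarea formula and Lemma \ref{ray} give
\begin{equation}\label{dom}
G\sigma\ge\int_0^\infty\lambda(y)\,\Xi_y\,dy\ge\frac29\int_0^\infty\lambda(y)\,v_y\,dy=\frac29\,G\bigl(\Lambda(h)\bigr).
\end{equation}
This proves the first assertion. Next, by \eqref{Xi},
\[
-\int_{\partial E_y}v_y\,\partial_\nu G\rho=\int_{E_y}v_y\,\rho-\int_{E_y}\nabla v_y\cdot\nabla G\rho=\int\rho\,\Xi_y-\int_{E_y^c}v_y\,\rho\le\int\rho\,\Xi_y .
\]
We multiply by $\lambda(y)^2/c$, integrate in $y$, and use \eqref{dom} and $\Xi_y\ge0$, to get
\[
\int\phi^2\,\nabla h\cdot\nabla G\rho\le M^\beta\int\rho\,G\sigma\le M^\beta\|\rho\|_*\|\sigma\|_* .
\]

\smallskip\noindent
\textbf{Step 3:} \emph{The main term.}

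For $0<y<y_1<\max h$, let $I,J,\Gamma,D$ be the quantities of Lemma \ref{pair} for the pair $E_{y_1}\subset\subset E_y$. Note that $D$ depends only on $y_1$. Since $-\nabla Gh=\int_0^\infty Y_y\,dy$, the coarea formula gives
\begin{align*}
c\int\phi^2\,\nabla h\cdot\nabla Gh&=\iint_{y<y_1}\bigl(\lambda(y)^2I+\lambda(y_1)^2J\bigr)\,dy\,dy_1,\\
\|\sigma\|_*^2&=2\iint_{y<y_1}\lambda(y)\lambda(y_1)\,\Gamma\,dy\,dy_1 .
\end{align*}
Let $z:=\lambda(y)/\lambda(y_1)\in[(y/y_1)^{2/11},1]$ and $\mu(z):=2cz-z^2$. Since $I\le\Gamma$,
\begin{equation}\label{diff}
c\Bigl(\|\sigma\|_*^2-\int\phi^2\,\nabla h\cdot\nabla Gh\Bigr)\ge\iint_{y<y_1}\lambda(y_1)^2\bigl(\mu(z)\Gamma-J\bigr)\,dy\,dy_1 .
\end{equation}

We claim that $\int_0^1\kappa(\mu(s^{2/11}))\,ds>0$. Indeed, by convexity, for $0<z\le1$,
\[
\frac1{\mu(z)}=\frac7{18}\Bigl(\frac1z+\frac1{18/7-z}\Bigr)\le\frac7{18}\Bigl(\frac1z+\frac7{18}(1-z)+\frac7{11}z\Bigr).
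\]
For $z=s^{2/11}$, the integrals over $(0,1)$ of $z$, $z^2$, and $1/z$ are $\frac{11}{13}$, $\frac{11}{15}$, and $\frac{11}9$. Hence
\[
\int_0^1\mu\,ds=\frac{1969}{1365}\in(1.4424,\,1.4425),\qquad\int_0^1\frac{ds}\mu\le\frac{497}{702}<0.708 .
\]
It follows that $\int_0^1(\frac{19}{25}\mu-1)\,ds>0.096$ and $\int_0^1(\frac{64}{81}\mu-\frac{16}9+\frac1\mu)\,ds<0.07$. Since $\frac{50}{39}\cdot0.07<0.09$, the claim holds.

By continuity we can fix $\delta\in(0,\frac12)$ such that $\int_0^1\kappa\bigl((1-2\delta)\mu(s^{2/11})\bigr)ds\ge0$. The function $\kappa$ is increasing on $(0,2]$, and $\mu$ is increasing on $[0,1]$ with $\mu(1)<2$. Therefore
\[
\int_0^{y_1}\kappa\bigl((1-2\delta)\mu(z)\bigr)\,dy\ge0\qquad\text{for every }y_1 .
\]
On the other hand, \eqref{kappa} and $\mu(z)\ge cz$ give
\[
\mu(z)\Gamma-J\ge2\delta cz\,\Gamma+\kappa\bigl((1-2\delta)\mu(z)\bigr)D .
\]
Thus the right-hand side of \eqref{diff} is at least $c\delta\|\sigma\|_*^2$. Together with Step 2, this proves \eqref{gap}.
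\end{proof}

\section{Interior $H^{-1}$ estimate for a power of $f(u)$}\label{s:energy}

In this section and the next, $f$ is as in Theorem \ref{main} and $u\in W^{1,2}(B_1)$ is a stable weak solution in $B_1\subset\R^9$. We write
\[
g:=f(u)\ge0,\qquad g_L:=\min\{g,L\},\qquad V:=f'_-(u)\ge0 .
\]
Being superharmonic, $u$ is locally bounded below. If $f$ is bounded, then $u$ is locally bounded; otherwise $\min\{f,L\}$ is constant near $+\infty$. In both cases the chain rule gives
\begin{equation}\label{chain}
g_L\in W^{1,2}_\loc(B_1),\qquad\nabla g_L=1_{\{g<L\}}V\,\nabla u\quad\text{a.e.}
\end{equation}
By approximation, the equation can be tested with bounded $W^{1,2}$ functions of compact support.

We fix an absolute constant $\ep>0$ such that
\begin{equation}\label{eps}
(1+\ep)(1-\delta)<1\qquad\text{and}\qquad(1+\ep)\,\frac{225}{176}<\frac97 .
\end{equation}

\begin{lemma}\label{dual}
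We have $\|g1_{B_{1/2}}\|_*\le C\|\nabla u\|_{L^2(B_1)}$. In addition, for every bounded Borel function $\psi\ge0$ vanishing outside $B_{4r_0}$,
\begin{equation}\label{dualstab}
\bigl\|\psi|\nabla g_L|\bigr\|_*^2\le(1+\ep)\int\psi^2\,\nabla g_L\cdot\nabla u .
\end{equation}
Here $C$ and $r_0\in(0,\frac18)$ are absolute constants.
\end{lemma}

\begin{proof}
For $\xi\in C_c^\infty(\R^9)$ and $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$, the Sobolev inequality gives
\[
\|\nabla(\chi\xi)\|_{L^2}\le(1+C\|\nabla\chi\|_{L^9})\|\nabla\xi\|_{L^2}.
\]
Testing the equation with $\chi|\xi|$, where $\chi=1$ in $B_{1/2}$, proves the first bound.

If $r_0$ is small, there is a logarithmic cut-off $\chi$ equal to $1$ in $B_{4r_0}$ and with $\|\nabla\chi\|_{L^9}$ as small as we wish. Since $V\ge0$, stability then gives $\int_{B_{4r_0}}V\xi^2\le(1+\ep)\|\nabla\xi\|_{L^2}^2$. By \eqref{chain} and the Cauchy--Schwarz inequality,
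\[
\Bigl(\int\psi|\nabla g_L|\,|\xi|\Bigr)^2\le\int_{B_{4r_0}}V\xi^2\ \int\psi^2\,\nabla g_L\cdot\nabla u,
\]
and \eqref{dualstab} follows.
\end{proof}

\begin{proposition}\label{energy}
We have $\|g^{13/11}1_{B_{2r_0}}\|_*<\infty$.
\end{proposition}

\begin{proof}
We prove that
\begin{equation}\label{implication}
\|g^{1+\beta_0}1_{B_R}\|_*<\infty\quad\Longrightarrow\quad\|g^{1+\beta}1_{B_{R-r_0}}\|_*<\infty
\end{equation}
for $(\beta_0,\beta,R)=(0,\frac19,4r_0)$ and for $(\beta_0,\beta,R)=(\frac19,\frac2{11},3r_0)$. In the first case the hypothesis holds by Lemma \ref{dual}, so the proposition will follow.

Let $\eta\in C_c^\infty(B_R)$, with $0\le\eta\le1$ and $\eta=1$ in $B_{R-r_0}$. Given $M>0$, we apply Proposition \ref{func} to
\[
h:=\eta\,g_L,\qquad\rho:=\eta\,(g-g_L).
\]
By Lemma \ref{dual} and dominated convergence, $\|\rho\|_*\to0$ as $L\to\infty$. We take any $L$ so large that $M^\beta\|\rho\|_*\le1$. Let $S:=\|\sigma\|_*$, which is finite. Our goal is to bound $S$. Below, $C$ may depend on $u$, $f$, and $\eta$, but not on $M$ or $L$.

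\smallskip\noindent
\textbf{Step 1:} \emph{Preliminary bounds.}

Set $\bar g:=g1_{B_R}$, $w:=1+G\bar g$, $\zeta:=G(\bar g^{1+\beta_0}+1_{B_R})$, and $\vartheta:=\beta_0/(1+\beta_0)\in\{0,\frac1{10}\}$. In $B_R$, the function $\zeta$ is bounded below by a positive constant, and $w\le C\zeta^{1-\vartheta}$ by H\"older's inequality. Since $G1_E\le C|E|^{2/9}$ for every set $E$, and $h\le\bar g\in L^1$, we have
\[
v_y\le C\min\{1,y^{-2/9}\}\qquad\text{and}\qquad v_y\le y^{-1-\beta_0}\zeta .
\]
Interpolating, $\sqrt{v_y}\le C\zeta^\vartheta y^{-\beta_0-(1-2\vartheta)/9}$. In both of our cases $\beta\le\beta_0+(1-2\vartheta)/9$. Therefore
\begin{equation}\label{phibounds}
\phi\le C(1+g^{\beta_0})\qquad\text{and}\qquad\phi\,w\le C\zeta\qquad\text{in }B_R .
\end{equation}

Next, testing $-\Delta w=\bar g$ with $\xi^2/w$ gives the Hardy inequality $\int(\bar g/w)\xi^2\le\|\nabla\xi\|_{L^2}^2$. Young's inequality gives $g^{4/11}\le g/w+w^{4/7}$. Also, $w\in W^{1,2}(B_R)\subset L^{18/7}(B_R)$, that is, $w^{4/7}\in L^{9/2}(B_R)$. By the H\"older and Sobolev inequalities we deduce
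\begin{equation}\label{hardy}
\int_{B_R}(1+g^{4/11})\,\xi^2\le C\|\nabla\xi\|_{L^2}^2\qquad\text{for all }\xi\in\dot H^1(\R^9).
\end{equation}

Finally, $u-G\bar g$ is harmonic in $B_R$, and
\[
\bigl(\eta\nabla G\bar g-\nabla G(\eta g)\bigr)(x)=\int\nabla G(x-z)\bigl(\eta(x)-\eta(z)\bigr)\bar g(z)\,dz .
\]
Hence
\begin{equation}\label{comm}
\eta\nabla u=\nabla G(h+\rho)+\mathbf e,\qquad\text{with }|\mathbf e|\le Cw .
\end{equation}

\smallskip\noindent
\textbf{Step 2:} \emph{We show that $S\le C$.}

By \eqref{phibounds}, $\sigma\le\phi\,\eta|\nabla g_L|+C(\bar g+\bar g^{1+\beta_0})$. Thus \eqref{dualstab} gives
\begin{equation}\label{ST}
S\le\sqrt{(1+\ep)T}+C,\qquad\text{where}\quad T:=\int\phi^2\eta^2\,\nabla g_L\cdot\nabla u .
\end{equation}
Since $\eta^2\nabla g_L=\eta\nabla h-h\nabla\eta$, \eqref{comm} yields
\[
T=\int\phi^2\,\nabla h\cdot\nabla G(h+\rho)+\int\phi^2\,\nabla h\cdot\mathbf e-\int\phi^2h\,\nabla\eta\cdot\nabla u .
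\]
The first term is at most $(1-\delta)S^2+S$, by \eqref{gap}. The second is at most $C\int\sigma\zeta\le CS$, by \eqref{phibounds}.

For the third term, note that $y\lambda(y)\le2\Lambda(y)$ and that $\Lambda(y)v_y\le\xi:=G(\Lambda(h))$. Hence $\phi^2h\le2\lambda(h)\xi$. Since $\lambda(h)^2\le1+g^{4/11}$, \eqref{hardy} and Proposition \ref{func} give
\[
\|\phi^2h\|_{L^2}\le C\|\nabla\xi\|_{L^2}=C\|\Lambda(h)\|_*\le CS .
\]
Altogether, $T\le(1-\delta)S^2+CS$. By \eqref{ST} and \eqref{eps}, we conclude that $S\le C$.

\smallskip\noindent
\textbf{Step 3:} \emph{Conclusion.}

We now have $\|\Lambda(h)\|_*\le C$. Letting first $L\to\infty$ and then $M\to\infty$, monotone convergence gives $\|(\eta g)^{1+\beta}\|_*<\infty$. This proves \eqref{implication}.
\end{proof}

\section{Interior $W^{2,2}$ estimate}\label{s:W22}

We first turn Proposition \ref{energy} into a decay estimate for the tail of $g$. Here we use that $f$ is finite on the whole line.

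\begin{lemma}\label{tail}
We have $\displaystyle\liminf_{L\to\infty}L^{4/11}\int_{B_{r_0}\cap\{g>L\}}g=0$.
\end{lemma}

\begin{proof}
We may assume that $f$ is unbounded. Adding a constant to $u$ and translating $f$, we may also assume that $u\ge0$ in $B_{2r_0}$. Let $H(t):=\int_0^tf^{2/11}$ and $\rho:=g^{13/11}1_{B_{2r_0}}$. The function $H$ is convex, and $0\le H(u)\le u\,g^{2/11}\in L^1(B_{2r_0})$. Approximating $H$ by convex functions with bounded derivative, we get
\[
-\Delta H(u)\le H'(u)\,g=\rho\qquad\text{in }\mathcal D'(B_{2r_0}).
\]
So $H(u)-G\rho$ is subharmonic in $B_{2r_0}$, and hence bounded above in $B_{r_0}$. By Fubini's theorem, the monotonicity of $f$, and Proposition \ref{energy},
\[
\int_0^\infty f(t)^{4/11}\Bigl(\int_{B_{r_0}\cap\{u>t\}}g\Bigr)dt\le\int_{B_{r_0}}\rho\,H(u)\le\int\rho\,(G\rho+C)<\infty .
\]
Thus the integrand on the left tends to zero along a sequence $t_k\to\infty$. Since $\{g>f(t_k)\}\subset\{u>t_k\}$, it suffices to take $L=f(t_k)$.
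\end{proof}

\begin{proposition}\label{W22}
We have $u\in W^{2,2}(B_{1/2})$ and, for an absolute constant $C$,
\begin{equation}\label{W22est}
\|D^2u\|_{L^2(B_{1/2})}\le C\|\nabla u\|_{L^2(B_1)},\qquad\|\nabla u\|_{L^2(B_{1/2})}\le C\|u\|_{L^1(B_1)} .
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1:} \emph{Proof of the first estimate.}

Let $\theta:=\frac{15}{22}$ and $k:=\frac{\theta^2}{2\theta-1}=\frac{225}{176}$. Given $M>0$, set
\[
\Phi(y):=\min\{y,M^{1-\theta}y^\theta\},\qquad\Psi(y):=\int_0^y(\Phi')^2 .
\]
Then $\Psi(y)=y$ for $y\le M$, and $\Psi(y)=M+k(\Phi(y)^2/y-M)$ for $y\ge M$. Hence
\begin{equation}\label{Psi}
\Psi(y)\le k\,\Phi(y)^2/y\le k\,\Phi(y)\qquad\text{for all }y>0 .
\end{equation}
Fix $\eta\in C_c^\infty(B_{r_0})$ with $0\le\eta\le1$ and $\eta=1$ in $B_{r_0/2}$. For $L>M$, let $N:=\|\eta\,\Phi(g_L)\|_{L^2}$. By Lemma \ref{kato}, Lemma \ref{dual}, and $\Phi(g_L)\le g$,
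\[
\sqrt c\,N\le\Bigl((1+\ep)\int\eta^2\,\nabla\Psi(g_L)\cdot\nabla u\Bigr)^{1/2}+C\|\nabla u\|_{L^2(B_1)} .
\]
Testing the equation with $\eta^2\Psi(g_L)$ and using \eqref{Psi}, we get
\begin{align*}
\int\eta^2\,\nabla\Psi(g_L)\cdot\nabla u&=\int\eta^2\,\Psi(g_L)\,g-2\int\eta\,\Psi(g_L)\,\nabla\eta\cdot\nabla u\\
&\le kN^2+kM^{2-2\theta}L^{4/11}\int_{B_{r_0}\cap\{g>L\}}g+CN\|\nabla u\|_{L^2(B_1)} .
\end{align*}
Since $(1+\ep)k<c$ by \eqref{eps}, it follows that
\[
N^2\le C\|\nabla u\|_{L^2(B_1)}^2+CM^{2-2\theta}L^{4/11}\int_{B_{r_0}\cap\{g>L\}}g,
\]
with $C$ an absolute constant. We let $L\to\infty$ along the sequence given by Lemma \ref{tail}, and then $M\to\infty$. This gives $\|\Delta u\|_{L^2(B_{r_0/2})}\le C\|\nabla u\|_{L^2(B_1)}$.

Our class of solutions is invariant under translations, dilations, and addition of constants. Hence the first estimate in \eqref{W22est} follows by covering and $L^2$ elliptic regularity.

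\smallskip\noindent
\textbf{Step 2:} \emph{Proof of the second estimate.}

By Step 1 and interpolation, for every $\tau>0$,
\[
\|\nabla u\|_{L^2(B_{1/2})}^2\le\tau\|\nabla u\|_{L^2(B_1)}^2+C_\tau\|u\|_{L^1(B_1)}^2 .
\]
After rescaling, the finite measure $m:=|\nabla u|^2dx$ satisfies
\[
r^{11}m(B_{r/2}(x))\le\tau\,r^{11}m(B_r(x))+C_0\qquad\text{whenever }B_r(x)\subset B_1,
\]
with $C_0:=C_\tau\|u\|_{L^1(B_1)}^2$. By Simon's absorption lemma (\cite{Simon}, stated in \cite[Lemma A.4]{CFRS}), this property, with $\tau$ a small absolute constant, implies $m(B_{1/2})\le CC_0$.
\end{proof}

\section{Interior regularity: proof of Theorem \ref{main} and Corollary \ref{morse}}\label{s:proof}

With Proposition \ref{W22} at hand, the test function of \cite[Lemma 2.1]{CFRS} is admissible. We combine it with Cabr\'e's radial Poincar\'e inequality and hole filling \cite{C22,C26}. We give the details because those references deal with smooth solutions.

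\begin{proof}[Proof of Theorem \ref{main}]
Regarding $u$ as a function on $\Omega\times\R^{9-n}$ preserves stability, by Fubini's theorem. So we may assume that $n=9$. By Proposition \ref{W22}, $u\in W^{2,2}_\loc(\Omega)$. After a translation and a dilation we may assume that $\overline B_2\subset\Omega$. We write $r=|x|$ and
\[
\mathcal R(s):=\int_{B_s}r^{-7}u_r^2\,dx,\qquad A:=B_1\setminus B_{1/2}.
\]

\smallskip\noindent
\textbf{Step 1:} \emph{We show that $\mathcal R(1/2)\le C\int_{B_{7/8}\setminus B_{5/8}}|\nabla u|^2$.}

Since $V=f'_-(u)\ge0$, Fatou's lemma extends \eqref{stab} to all $W^{1,2}$ functions with compact support. In particular $V|\nabla u|^2\in L^1_\loc$, and letting $L\to\infty$ in \eqref{chain} gives $\nabla f(u)=V\nabla u$. Hence $z:=x\cdot\nabla u\in W^{1,2}_\loc$ solves $\Delta z+Vz=2\Delta u$, and all three terms are in $H^{-1}_\loc$.

Let $\eta$ be Lipschitz with compact support. Testing this equation with $z\eta^2$ and using \eqref{stab} with $\xi=z\eta$, we get $2\int z\,\Delta u\,\eta^2\le\int z^2|\nabla\eta|^2$. For $W^{2,2}$ functions we have $2z\Delta u=\dv(2z\nabla u-|\nabla u|^2x)+7|\nabla u|^2$. Therefore
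\[
\int\Bigl(\bigl(7\eta^2+x\cdot\nabla\eta^2\bigr)|\nabla u|^2-2z\,\nabla u\cdot\nabla\eta^2-z^2|\nabla\eta|^2\Bigr)dx\le0 .
\]
Take $\eta=\max\{r,s\}^{-7/2}\chi$, where $\chi\in C_c^\infty(B_{7/8})$ equals $1$ in $B_{5/8}$. The integrand is nonnegative in $B_s$, and equals $\frac74r^{-7}u_r^2$ in $B_{5/8}\setminus B_s$. The claim follows by letting $s\to0$.

\smallskip\noindent
\textbf{Step 2:} \emph{There is $a\in\R$ such that $\|u-a\|_{L^1(A)}\le C\|u_r\|_{L^1(A)}$.}

This inequality of \cite{C22} holds for all superharmonic functions, and by mollification it suffices to prove it for smooth ones. Fix $\chi\in C_c^\infty(\frac12,1)$ with $\chi\ge0$ and $\int\chi=1$, and let $U(\omega):=\int\chi(r)u(r\omega)\,dr$. Then $\|u-U(x/|x|)\|_{L^1(A)}\le C\|u_r\|_{L^1(A)}$. Also, $\Delta u\le0$ gives
\[
\Delta_{S^8}U\le-\int\chi\,(r^2u_{rr}+8ru_r)\,dr\le C\int_{1/2}^1|u_r|\,dr .
\]
Since $\Delta_{S^8}U$ has zero average, its $L^1$ norm is at most $C\|u_r\|_{L^1(A)}$. The Green function of the sphere is integrable, so the same bound holds for $\|U-a\|_{L^1(S^8)}$, where $a$ is the average of $U$.

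\smallskip\noindent
\textbf{Step 3:} \emph{Conclusion.}

We cover $B_{7/8}\setminus B_{5/8}$ by finitely many balls whose doubles lie in $A$, and apply in each of them the second estimate in \eqref{W22est} to $u-a$. By Steps 1 and 2,
\[
\mathcal R(1/2)\le C\|u_r\|_{L^1(A)}^2\le C\bigl(\mathcal R(1)-\mathcal R(1/2)\bigr),
\]
and $\mathcal R(1)\le C\|\nabla u\|_{L^2(B_1)}^2$. The displayed inequality holds at all smaller scales, so $\mathcal R(2^{-j})$ decays geometrically. Hence
\[
\int_{B_1}r^{-8}|u_r|\,dx\le C\sum_{j\ge0}\mathcal R(2^{-j})^{1/2}\le C\|\nabla u\|_{L^2(B_1)} .
\]
The integral on the left controls the difference between the averages of $u$ on any two spheres $\partial B_s$, $s\le1$. The same argument applies around every point of $B_1$. Thus $|u(x_0)|\le C\|u\|_{W^{1,2}(B_2)}$ at each Lebesgue point $x_0\in B_1$.

We have proved that $u\in L^\infty_\loc(\Omega)$. Since $f$ is locally Lipschitz, elliptic regularity gives $u\in C^2(\Omega)$. Finally, \eqref{apriori} follows from \cite[Theorem 1.2]{CFRS}.
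\end{proof}

\begin{proof}[Proof of Corollary \ref{morse}]
The case $n=1$ is immediate. For $n\ge2$ we use the standard fact that finite index implies local stability \cite[Proposition 1.5.1]{Dup}. Indeed, suppose that \eqref{stab} fails in every ball centered at $x_0$. Since points have zero capacity and $f'_-(u)\in L^1_\loc$, it then fails in infinitely many disjoint annuli around $x_0$, and the index is infinite. Hence Theorem \ref{main} applies in a neighborhood of each point.
\end{proof}

\end{document}
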